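\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage[utf8]{inputenc}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Minimal control time for the KdV equation]{The minimal time for controlling the Korteweg--de Vries equation from the right endpoint on domains of critical length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Korteweg--de Vries (KdV) equation on a domain of critical length, with one Neumann controller at the right endpoint. The linearised model then has finitely many unreachable modes, which rotate with frequencies $p_1,\dots,p_n$. The nonlinear model is known to be locally controllable in large time but not in small time, and the threshold between the two regimes has been an open problem. We prove that, for all but finitely many critical lengths outside $2\pi\N$, the minimal time lies between $\max_j\pi/p_j$ and $\sum_j\pi/p_j$. In particular, for these lengths it is exactly $\pi/p_1$ when the unreachable space is two dimensional. The results hold for $L^2$ states and small $L^2$ controls, and for both null and exact controllability. The lower bound comes from writing the second order effect of the control in terms of one entire function, and from a positivity principle which holds on time intervals of exactly half a period.
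\end{abstract}

\maketitle

\section{Introduction}
The subject of this article is the time that a controller at the right endpoint of $\Omega=(0,L)$ needs in order to steer the Korteweg--de Vries (KdV) equation. The model is
\begin{equation}\label{kdv}
\begin{cases}
u_t+u_x+u_{xxx}+uu_x=0 & \text{in }\Omega\times(0,T),\\
u(0,t)=u(L,t)=0,\quad u_x(L,t)=V(t) & \text{in }(0,T),\\
u(x,0)=u_0(x) & \text{in }\Omega,
\end{cases}
\end{equation}
with real valued data $u_0\in L^2(\Omega)$ and $V\in L^2(0,T)$. The linearised model is obtained by dropping $uu_x$. We write $\|\cdot\|$ for the norm of $L^2(\Omega)$, and $\N=\{1,2,\dots\}$.

We call \eqref{kdv} \emph{locally controllable at time $T$} if for every $\epsilon>0$ there is $\delta>0$ such that any two states of norm less than $\delta$ are joined in time $T$ by a control with $\|V\|_{L^2(0,T)}<\epsilon$. If this is required only for the final state $0$, we speak of \emph{local null controllability}. The \emph{minimal time} $T_*(L)$ is the infimum of the times at which \eqref{kdv} is locally controllable.

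Rosier \cite{Ros} proved that $T_*(L)=0$ unless $L$ belongs to the set of \emph{critical lengths}
\[
\mathcal N=\Big\{2\pi\sqrt{K/3}\ :\ K=k^2+kl+l^2,\ k,l\in\N\Big\}.
\]
Outside $\mathcal N$, Coron and L\"u \cite{CL} constructed Neumann feedbacks with any prescribed rate of decay. \"Ozsar{\i} and Batal \cite{OB} used a Dirichlet controller to stabilize the equation from the right endpoint at every length. Their rate is small, and they raised the question of how fast the right endpoint can act when the length is critical. We study this question for the Neumann controller alone. In this case there is a limit which no control strategy can overcome, and our aim is to compute it.

\subsection{Motivation}
Let $L=2\pi\sqrt{K/3}$ be critical. Each representation $K=k^2+kl+l^2$ with $k\ge l\ge1$ gives an unreachable mode of the linearised model, with frequency
\begin{equation}\label{p}
p=\frac{(k-l)(2k+l)(k+2l)}{(3K)^{3/2}}.
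\end{equation}
The frequency $0$ occurs exactly when $L\in2\pi\N$. For these lengths, a recent preprint of Zhuo and Liu \cite{ZL} shows that $T_*(L)=\infty$, contrary to a statement in \cite{CC04}. We therefore assume throughout that $L\in\mathcal N\setminus2\pi\N$, and we denote the frequencies, which are positive and distinct, by $p_1,\dots,p_n$.

Using the power series method introduced by Coron and Cr\'epeau \cite{CC04}, Cerpa \cite{Cer} ($n=1$) and Cerpa and Cr\'epeau \cite{CC09} (all $n$) proved that $T_*(L)<\infty$. Their controls push the unreachable modes through the nonlinear term and wait for them to rotate. When $n=1$ this takes half a period, $\pi/p_1$. Coron, Koenig and Nguyen \cite{CKN} discovered that some waiting is necessary when $3\nmid K$, and Niu and Xiang \cite{NX} treated the remaining case. These two works assume that the control is small in a Sobolev norm. Zhuo and Liu \cite{ZL} obtained $T_*(L)>0$ for controls which are small in $L^2$. All three obstructions hold for sufficiently short times, and they do not locate the threshold. The following is Open Problem 1.5 of \cite{CKN}; see also \cite[Remark 1.5]{ZL}.

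\begin{prob}\label{prob}
What is the value of $T_*(L)$ on a domain of critical length?
\end{prob}

To our knowledge, it was not known for any $L\in\mathcal N\setminus2\pi\N$.

\subsection{Loops and their symbol}
By a \emph{loop} we mean a trajectory $z$ of the linearised model which starts and ends at rest. At second order, a loop moves the mode of frequency $p$ by an amount which is quadratic in $z$. As in \cite{CKN}, we study this quantity with the Fourier transform in time. Loops are parametrized by one function $f(t)$, in the spirit of the flatness approach \cite{MRRR}, and a suitable component of the displacement is a positive multiple of
\begin{equation}\label{B}
B_\Sigma(f)=\int_\R\Sigma(\omega)\Re\Big(\hat f(\omega-\tfrac p2)\,\overline{\hat f(\omega+\tfrac p2)}\Big)\,d\omega .
\end{equation}
The \emph{symbol} $\Sigma$ is an explicit entire function, which is real on $\R$.

Our first observation is that $B_\Sigma(f)\ge0$ for every nonnegative entire symbol of small order, provided that $f$ is supported where $|t|\le\pi/(2p)$. The actual symbol need not be nonnegative, but it grows exponentially outside a bounded set. The second observation is that this growth is enough: a Poincar\'e inequality of very high order absorbs the negative part. To pass to the nonlinear model with $L^2$ controls, we use the Lax pair and a cubic correction, both taken from \cite{ZL}, and then a compactness argument which does not require $T$ to be small.

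\subsection{Main results}

\begin{thm}[Minimal time]\label{main}
There is an absolute constant $L_0$ such that, for every $L\in\mathcal N\setminus2\pi\N$ with $L\ge L_0$,
\[
\max_{1\le j\le n}\frac\pi{p_j}\ \le\ T_*(L)\ \le\ \sum_{j=1}^n\frac\pi{p_j}.
\]
In particular, if $K$ has only one representation with $k>l\ge 1$, then
\[
T_*(L)=\frac{\pi\,(3K)^{3/2}}{(k-l)(2k+l)(k+2l)}.
\]
The same statements hold for the minimal time of local null controllability.
\end{thm}

The exact formula applies to infinitely many lengths, for instance whenever $K$ is a large prime congruent to $1$ modulo $3$. Theorem \ref{main} is the combination of the next two results.

\begin{thm}[Obstruction]\label{obs}
Let $L\in\mathcal N\setminus2\pi\N$, $L\ge L_0$, let $p$ be one of its frequencies, and let $0<T<\pi/p$. There are $\psi\in C_c^\infty(\Omega)$ and $c>0$ such that, whenever $0<\rho<c$ and $\|V\|_{L^2(0,T)}<c$, the solution of \eqref{kdv} with $u_0=\rho\psi$ satisfies $\|u(T)\|\ge c\rho$.
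\end{thm}

\begin{thm}[Controllability]\label{con}
For every $L\in\mathcal N\setminus2\pi\N$, the model \eqref{kdv} is locally controllable at every time $T>\sum_j\pi/p_j$.
\end{thm}

The main contribution is Theorem \ref{obs}. Theorem \ref{con} refines the rotation argument of \cite{Cer,CC09}, and for $n=1$ it is Cerpa's theorem.

\begin{rem}
The minimal time is unbounded: along the lengths with $k=l+1$ one has $T_*(L)=(3/2+o(1))L$. Indeed, by \eqref{v} below, this pair has $\pi/p\sim3L/2$. The identity $4K=3(k+l)^2+(k-l)^2$ shows that any other pair has $k-l\gtrsim L^{1/2}$, hence $\pi/p\lesssim L^{1/2}$. Finally, $n=L^{o(1)}$.
\end{rem}

\begin{rem}
Theorem \ref{obs} also limits rapid stabilization. Suppose that a Neumann feedback gives $\|u(t)\|\le Ce^{-rt}\|u_0\|$ for small data, with controls which tend to zero in $L^2(0,T)$ together with the data. Then $C\ge c'e^{rT}$ for each $T<\pi/p$, where $c'>0$ depends only on $L$ and $T$.
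\end{rem}

\begin{rem}
Problem \ref{prob} is not solved for every length. We have not computed $L_0$, so the smallest length $2\pi\sqrt{7/3}$ is not covered, and for $n\ge2$ the two bounds differ. The restriction $L\ge L_0$ is used only to prove the scalar inequality \eqref{scalar}. We make no claim about large controls or about $T=T_*(L)$.
\end{rem}

We use the following known facts. Let $X_T=C([0,T];L^2(\Omega))\cap L^2(0,T;H_0^1(\Omega))$.
\begin{itemize}
\item[(F1)] The map $(u_0,V)\mapsto u\in X_T$ is defined and smooth near the origin of $L^2(\Omega)\times L^2(0,T)$. This follows from the linear and bilinear estimates of \cite{Ros} and the implicit function theorem. If $u_0\in C_c^\infty(\Omega)$ and $V\in C_c^\infty(0,T)$, then $u$ is smooth \cite{BSZ}.
\item[(F2)] For $\omega\in\C$, the equation $i\omega y+y'+y'''=0$ has a nonzero solution with $y=y'=0$ at both endpoints if and only if $\omega\in\{\pm p_1,\dots,\pm p_n\}$. The real and imaginary parts of these solutions span a space $M$ of dimension $2n$. For every $T>0$, the states which the linearised model reaches from $0$ in time $T$ form the space $M^\perp$ \cite{Ros,CC09}.
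\item[(F3)] The number $n$ is at most the number of divisors of $K$. Hence $n=O(L^\delta)$ for every $\delta>0$.
\end{itemize}

\section{Obstruction}
Here we prove Theorem \ref{obs}. We first compute the symbol, then show that its quadratic form is positive, and finally treat the nonlinear model.

Put $\cL=\partial_t+\partial_x+\partial_x^3$ and $[w]=w|_{x=L}-w|_{x=0}$. Single integrals without limits are taken over $\Omega$. We shall often use
\begin{align}
\cL(\xi\zeta)&=\xi\cL\zeta+\zeta\cL\xi+3(\xi_x\zeta_x)_x,\label{prod}\\
\frac d{dt}\int\xi\zeta&=\int(\xi\cL\zeta+\zeta\cL\xi)-\big[(\xi+\xi_{xx})\zeta-\xi_x\zeta_x+\xi\zeta_{xx}\big].\label{green}
\end{align}
If $\cL\xi=\cL w_1=\cL w_2=0$ and $\xi=\xi_x=0$ at both endpoints, these give
\begin{equation}\label{triple}
\frac d{dt}\int\xi w_1w_2=-3\int\xi_x\,\partial_xw_1\,\partial_xw_2-[\xi_{xx}w_1w_2].
\end{equation}

\subsection{Linearised model}
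From now on, a \emph{loop} is a real smooth function $z$ on $[0,L]\times\R$, compactly supported in time, such that $\cL z=0$ and $z(0,t)=z(L,t)=0$. We write $\hat z(x,\omega)=\int_\R z(x,t)e^{-i\omega t}dt$.

Let $P(\eta)=\eta^3-\eta$, and let $\eta_1,\eta_2,\eta_3$ be the roots of $P(\eta)=\omega$. The solution of
\begin{equation}\label{ode}
i\omega y+y'+y'''=0
\end{equation}
with $y(0)=y'(0)=0$ and $y''(0)=-1$ is the divided difference
\[
G(x,\omega)=\sum_{j=1}^3\frac{e^{i\eta_jx}}{P'(\eta_j)} .
\]
It is entire in $\omega$, of order at most $1/3$. It satisfies $G(-x,\omega)=G(x,-\omega)$, and this equals $\overline{G(x,\omega)}$ for real $\omega$. Since $\eta_1+\eta_2+\eta_3=0$ and $P'(\eta_1)P'(\eta_2)=-(\eta_1-\eta_2)^2P'(\eta_3)$, we also have
\begin{equation}\label{wr}
(G_x^2-GG_{xx})(x,\omega)=-G(-x,\omega).
\end{equation}
Define
\[
\Phi(x,\omega)=G_x(L,\omega)G(x,\omega)-G(L,\omega)G_x(x,\omega),\qquad A(\omega)=-G_x(L,\omega).
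\]
Then $\Phi$ solves \eqref{ode} and vanishes at both endpoints. Using the derivative of \eqref{wr}, we find
\begin{equation}\label{traces}
\Phi_x(0,\omega)=G(L,\omega),\qquad\Phi_{xx}(0,\omega)=A(\omega),\qquad\Phi_{xx}(L,\omega)=A(-\omega).
\end{equation}

Put $\omega_0=2/(3\sqrt3)=0.3849\ldots$. For real $\omega$ with $|\omega|\le\omega_0$ the three roots are real. For $\omega>\omega_0$ they are $\lambda$ and $-\lambda/2\pm iq$, where $q>0$ and
\begin{equation}\label{q}
\lambda=\tfrac2{\sqrt3}\sqrt{1+q^2},\qquad\omega=\omega(q):=\omega_0\sqrt{1+q^2}\,(1+4q^2),\qquad\frac{d\lambda}{d\omega}=\frac1{4q^2+3}.
\end{equation}
Suppose that $q\ge q_*>0$. Then $|\eta_j|\asymp q$, $|P'(\eta_j)|\asymp q^2$ and $d\eta_j/d\omega=O(q^{-2})$, with constants depending only on $q_*$. In the sums which define $G(L,\omega)$ and $A(\omega)$, the root $-\lambda/2-iq$ contributes the exponential $e^{Lq-iL\lambda/2}$. The ratio of the other two terms to this one is $O(e^{-Lq})$, and its derivative in $\omega$ is $O(Lq^{-2}e^{-Lq})$. Hence, when $Lq$ is large,
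\begin{equation}\label{asy}
|G(L,\omega)|\asymp\frac{e^{Lq}}{q^2},\qquad|A(\omega)|\asymp\frac{e^{Lq}}q,\qquad
\frac d{d\omega}\arg A(\omega)=-\frac{L\,\big(1+O(1/(Lq))\big)}{2(4q^2+3)} .
\end{equation}

Fix a frequency $p$, let $(k,l)$ be its pair, and set $m=k-l$. At $\omega=p$ the roots are $\frac{2\pi}{3L}(2k+l,\,-m,\,-k-2l)$. They are real and distinct, so $p<\omega_0$. All of them satisfy
\[
e^{i\eta_jL}=e^{-2i\theta},\qquad\text{where }\theta\in\{0,\tfrac\pi3,\tfrac{2\pi}3\},\quad\theta\equiv\tfrac{\pi m}3\pmod\pi .
\]
Thus $G(\cdot,p)$ is the solution in (F2), and $G_{xx}(L,p)=-e^{-2i\theta}$. Since $\sum_j1/P'(\eta_j)$ vanishes identically, we have $\partial_\omega G(L,p)=iLe^{-2i\theta}\sum_jP'(\eta_j)^{-2}\ne0$. By (F2), $\Phi(\cdot,\omega)$ vanishes identically only at the points $\pm p_j$, and we have just seen that these zeros are simple. Therefore
\[
\Psi(x,\omega)=\frac{\Phi(x,\omega)}{Z(\omega)},\qquad Z(\omega)=\prod_{j=1}^n(\omega^2-p_j^2),
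\]
is entire in $\omega$, and $\Psi(\cdot,\omega)\not\equiv0$ for every $\omega$.

For an interval $I$, let $\cG(I)$ be the space of real functions $f$ with compact support in $I$ such that $\hat f(\omega)=O(e^{-c|\omega|^{1/2}})$ on $\R$ for some $c>0$. This space contains the real functions of Gevrey class $2$ with compact support in $I$.

\begin{lem}\label{flat}
If $z$ is a loop supported in a compact time interval $I$, then $\hat z=\hat f\,\Psi$ for a real $f\in C_c^\infty(\R)$ supported in $I$. Conversely, each $f\in\cG(I)$ defines such a loop.
\end{lem}

\begin{proof}
For $\omega\ne\pm p_j$, the solutions of \eqref{ode} which vanish at both endpoints are the multiples of $\Psi(\cdot,\omega)$. So $\hat z=\hat f\Psi$ with a scalar factor $\hat f$, which is entire because $\Psi(\cdot,\omega)\not\equiv0$. By \eqref{traces},
\[
\hat f(\omega)\,G(L,\omega)=Z(\omega)\,\hat z_x(0,\omega).
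\]
Hence $\hat f$ decreases rapidly on $\R$, by \eqref{asy}. An entire quotient of functions of exponential type has exponential type, and a factor of order less than one does not change the indicator \cite{Lev}. The Paley--Wiener theorem gives the first claim; $f$ is real since $\Psi(x,-\omega)=\overline{\Psi(x,\omega)}$ on $\R$. The same theorem gives the converse, because $\Psi$ has order at most $1/3$.
\end{proof}

We test loops against the real mode
\[
\Theta(x,t)=\Re\big(-ie^{i\theta}e^{ipt}G(x,p)\big),\qquad J(z)=-\int_\R\int\Theta_xz^2\,dt .
\]

\begin{lem}\label{symbol}
Put $\omega_\pm=\omega\pm p/2$. The function
\begin{equation}\label{Sigma}
\Sigma(\omega)=\frac{\Im\big(e^{i\theta}A(\omega_-)\overline{A(\omega_+)}\big)}{\omega_-\omega_+Z(\omega_-)Z(\omega_+)},\qquad\omega\in\R,
\end{equation}
extends to an even entire function of order at most $1/3$. If $\hat z=\hat f\Psi$ with $f\in\cG(I)$, then
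\begin{equation}\label{cplx}
ie^{i\theta}\int_\R\int e^{ipt}G_x(x,p)z^2\,dt=\frac1{3\pi}\int_\R\Sigma(\omega)\hat f(\omega_-)\overline{\hat f(\omega_+)}\,d\omega .
\end{equation}
In particular, $3\pi J(z)=B_\Sigma(f)$.
\end{lem}

\begin{proof}
Let $D(\omega)=\int G_x(x,p)\Phi(x,\omega_-)\Phi(x,-\omega_+)\,dx$. For $\omega\neq0$, the function $W=i(\Phi+\Phi_{xx})/\omega$ solves \eqref{ode}, and $W_x=\Phi$. Apply \eqref{triple} to
\[
\xi=e^{ipt}G(x,p),\qquad w_1=e^{i\omega_-t}W(x,\omega_-),\qquad w_2=e^{-i\omega_+t}W(x,-\omega_+).
\]
The product of these functions does not depend on $t$. Using \eqref{traces}, we obtain
\begin{equation}\label{D}
-3D(\omega)=\frac{A(\omega_-)A(-\omega_+)-e^{-2i\theta}A(-\omega_-)A(\omega_+)}{\omega_-\omega_+}.
\end{equation}
Consequently $\frac23\Sigma(\omega)=ie^{i\theta}\int G_x(x,p)\Psi(x,\omega_-)\Psi(x,-\omega_+)\,dx$. This formula gives the extension, and \eqref{cplx} follows from Plancherel's identity.
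\end{proof}

\subsection{Positivity on half a period}
In the rest of this section,
\[
\tau=\pi/p,\qquad I=[-\tau/2,\tau/2],
\]
so that $\cos pt\ge0$ on $I$. Our goal is the following proposition.

\begin{prop}\label{lin}
There is an absolute constant $L_0$ with the following property. If $L\ge L_0$, then there is $c>0$ such that $J(z)\ge c\int_\R f^2dt$ for every loop $\hat z=\hat f\Psi$ supported in the interior of $I$.
\end{prop}

We use the notation \eqref{B} for general symbols. If $\Pi$ is a real polynomial, then Plancherel's identity gives
\begin{equation}\label{square}
B_{\Pi(\omega_-)\Pi(\omega_+)}(f)=2\pi\int_I\cos(pt)\,|\Pi(-i\partial_t)f|^2dt\ \ge0,\qquad f\in\cG(I).
\end{equation}

\begin{lem}\label{pos}
If $E$ is entire of order less than $1/2$ and $E\ge0$ on $\R$, then $B_E(f)\ge0$ for all $f\in\cG(I)$.
\end{lem}

\begin{proof}
The finite sums of symbols $\Pi(\omega_-)\Pi(\omega_+)$ form a cone which is closed under multiplication. It contains the positive constants. For real $a$ and $b$, it also contains
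\[
(\omega-a)^2+b^2=(\omega_--a)(\omega_+-a)+b^2+p^2/4.
\]
So it contains every nonnegative polynomial, and for these the claim follows from \eqref{square}.

In general, the real zeros of $E$ have even multiplicity, and the other zeros occur in conjugate pairs. By Hadamard's theorem, $E$ is the pointwise limit of partial products which are nonnegative polynomials. They have a common bound $C\exp(|\omega|^\mu)$ with $\mu<1/2$. We conclude by dominated convergence.
\end{proof}

In the next inequality the precise value $4/e$ of the constant will matter.

\begin{lem}\label{poinc}
For $N\ge1$, $0<\Lambda\le4N/(e\tau)$ and $f\in\cG(I)$,
\[
\int_If^2dt\le10N^3\Lambda^{-2N-2}\int_I\cos(pt)\,|f^{(N+1)}|^2dt .
\]
\end{lem}

\begin{proof}
We may assume $\Lambda=4N/(e\tau)$. Let $y=f^{(N)}$, so that $(i\omega)^N\hat f(\omega)=\int_Iye^{-i\omega t}dt$. This integral does not change if we subtract from $e^{-i\omega t}$ a polynomial of degree less than $N$. We subtract the interpolating polynomial at the $N$ Chebyshev nodes of $I$, which leaves an error of at most $2(|\omega|\tau/4)^N/N!$. Since $N!\ge(N/e)^N$, we obtain
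\[
|\hat f(\omega)|\le2\max(\Lambda,|\omega|)^{-N}\|y\|_{L^1},\qquad\text{hence}\qquad\int_If^2dt\le\frac8\pi\Lambda^{1-2N}\|y\|_{L^1}^2 .
\]
The function $y$ has mean zero, and $2\operatorname{dist}(t,\partial I)\le\tau\cos pt$ on $I$. Therefore
\[
\|y\|_{L^1}\le2\int_I\operatorname{dist}(t,\partial I)|y'|\,dt\le\tau^{3/2}\Big(\int_I\cos(pt)|y'|^2dt\Big)^{1/2}.
\]
Finally, $(8/\pi)(\tau\Lambda)^3\le10N^3$.
\end{proof}

We shall take $N$ close to $\nu L$, where $\nu$ depends on the speed
\begin{equation}\label{v}
v=\frac L\tau=\frac{2m}9\Big(3-\frac{m^2}K\Big).
\end{equation}
Here we used \eqref{p} and $(2k+l)(k+2l)=3K-m^2$. Note that $m^2<K$. If $K\ge200$, then $0.66\le v\le2/3$ for $m=1$, and $v\ge1.32$ for $m\ge2$.

\begin{lem}\label{param}
There is an absolute constant $c_0>0$ such that, for each $v\in[0.66,2/3]\cup[1.32,\infty)$, one can choose $q_1,\nu\in[c_0\sqrt v,\sqrt v/c_0]$ with $4q_1^2+3\ge1.52v$ and
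\begin{equation}\label{gain}
\nu\log\frac{\omega(q)}\Lambda\le q-q_1-c_0q\quad\text{for all }q\ge q_1,\qquad\text{where }\Lambda=\frac{4\nu v}e .
\end{equation}
\end{lem}

\begin{proof}
For $v\le2/3$, take $\nu=2/5$ and $q_1=10^{-3}$. The inequality $\log(1+x^2)\le x$ for $x\ge0$ gives $\log(\omega(q)/\omega_0)\le5q/2$. Hence
\[
q-\nu\log(\omega(q)/\Lambda)\ge\nu\log(\Lambda/\omega_0)>0.003 .
\]
The left hand side is asymptotic to $q$ at infinity, so \eqref{gain} follows.

For $v\ge1.32$, put $r=\sqrt{q^2+1/2}$ and take
\[
\nu=\tfrac12\sqrt{\omega_0v},\qquad r_1^2=q_1^2+\tfrac12=0.38v .
\]
Then $q_1^2\ge10^{-3}v$ and $4q_1^2+3=1.52v+1$. The inequality of arithmetic and geometric means gives $\omega(q)\le4\omega_0r^3$, that is, $\omega(q)/\Lambda\le e(r/3\nu)^3$. Also $q-q_1\ge r-r_1$. Hence
\[
q-q_1-\nu\log\frac{\omega(q)}\Lambda\ge h(r)-r_1,\qquad h(r)=r-\nu-3\nu\log\frac r{3\nu}.
\]
The minimum of $h$ is $2\nu$, and by homogeneity $h(r)\ge cr$ with an absolute $c>0$. Since $r_1/(2\nu)=(0.38/\omega_0)^{1/2}<1$, the claim follows.
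\end{proof}

\begin{proof}[Proof of Proposition \ref{lin}]
Take $q_1,\nu,\Lambda$ from Lemma \ref{param}, and put
\[
\omega_1=\omega(q_1),\qquad N=\lceil\nu L\rceil,\qquad C_0=e^{(2+c_0)Lq_1}.
\]
We claim that, for large $L$,
\begin{equation}\label{scalar}
\Sigma(\omega)+C_0\ \ge\ 20N^3C_0\,\Lambda^{-2N-2}(\omega_-\omega_+)^{N+1}\qquad\text{for all }\omega\in\R.
\end{equation}
Assume this for the moment. For $f\in\cG(I)$, Lemma \ref{pos}, \eqref{square} and Lemma \ref{poinc} give
\[
\frac{B_\Sigma(f)}{2\pi C_0}\ge20N^3\Lambda^{-2N-2}\int_I\cos(pt)|f^{(N+1)}|^2dt-\int_If^2dt\ge\int_If^2dt .
\]
By Lemma \ref{symbol}, this is the required inequality. For a general loop, we convolve in time with a Gevrey mollifier and pass to the limit.

It remains to prove \eqref{scalar}. Below, implicit constants are absolute, and $o(1)$ refers to $L\to\infty$, uniformly in $(k,l)$ and $\omega$. We have $q_1\gtrsim1$ and $p=\pi v/L\lesssim q_1^2/L$. Moreover, $\omega_1-\omega(q_1/2)\gtrsim q_1^2$, and $dq/d\omega=O(q^{-2})$ for $q\ge q_1/2$. Thus, if $\omega=\omega(q)$ with $q\ge q_1$, then the parameter in \eqref{q} equals $q+O(1/L)$ throughout $[\omega_-,\omega_+]$.

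\smallskip
\textbf{Step 1 - High frequencies:} Let $\omega=\omega(q)$ with $q\ge q_1$. By \eqref{asy},
\[
\Delta:=\arg A(\omega_-)-\arg A(\omega_+)=(1+o(1))\frac{\pi v}{2(4q^2+3)}\le(1+o(1))\frac\pi{3.04}.
\]
Since $0\le\theta\le2\pi/3$, it follows that $\sin(\theta+\Delta)\gtrsim q^{-2}$. The numerator in \eqref{Sigma} is therefore $\gtrsim q^{-4}e^{2Lq}$. The denominator is positive and at most $(Cq^3)^{4n+2}$. By (F3),
\begin{equation}\label{high}
\Sigma(\pm\omega(q))\ge e^{(2-o(1))Lq},\qquad q\ge q_1.
\end{equation}

\textbf{Step 2 - Low frequencies:} Let $\mathcal D$ be the set of complex numbers at distance at most $1/L$ from $[-\omega_1,\omega_1]$. For $\omega\in\mathcal D$, each of the four numbers $\pm\omega_\pm$ is within $1/L$ of a real $\omega'$ with $|\omega'|\le\omega_1+p/2$. Since $P(\eta)-\omega'=\prod_j(\eta-\eta_j(\omega'))$, each of its roots is within $L^{-1/3}$ of a root for $\omega'$. These roots thus satisfy $|\Im\eta|\le q_1+o(1)$ and $|\eta|\lesssim q_1$.

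The function $A$ is the second divided difference of $-i\eta e^{i\eta L}$ at the three roots. It is bounded by the maximum of the second derivative of this function on their convex hull. Hence $|A(\pm\omega_\pm)|\le e^{(1+o(1))Lq_1}$ on $\mathcal D$.

The $4n+2$ zeros of the denominator in \eqref{Sigma} lie in $[-\omega_1,\omega_1]$, because $\omega_0+p/2<\omega_1$. Its modulus on $\partial\mathcal D$ is therefore at least $L^{-4n-2}$. Now \eqref{D}, (F3) and the maximum principle give
\begin{equation}\label{low}
|\Sigma(\omega)|\le e^{(2+o(1))Lq_1}\le C_0/2,\qquad|\omega|\le\omega_1 .
\end{equation}

\textbf{Step 3 - Comparison:} By \eqref{gain}, for $q\ge q_1$,
\[
20N^3\big(\omega(q)/\Lambda\big)^{2N+2}\le e^{2L(q-q_1)-(2c_0-o(1))Lq}.
\]
We also have $|\omega_-\omega_+|\le\max(|\omega|,\omega_1)^2$. For $|\omega|\le\omega_1$, the right hand side of \eqref{scalar} is thus at most $C_0/2$, and we use \eqref{low}. For $|\omega|=\omega(q)\ge\omega_1$, it is at most $e^{(2-c_0+o(1))Lq}$, and we use \eqref{high}. This proves \eqref{scalar}.
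\end{proof}

\subsection{Nonlinear model}
Fix $L\ge L_0$ and $T<\tau$. Constants may now depend on $L$ and $T$. We translate time so that the control acts on $[t_0,t_1]=[-T/2,T/2]$, and we abbreviate $L^r(t_0,t_1;H^j(\Omega))$ by $L^rH^j$.

Put $H=\Theta_{xx}$. Since $\cL\Theta=0$ and $\Theta=\Theta_x=0$ at the endpoints, we have $H_x=H+H_{xx}=0$ there. Moreover,
\begin{equation}\label{H}
H(L,t)=\gamma-\kappa,\qquad H(0,t)=-\gamma-\kappa,\qquad\gamma=\sin\theta\cos pt,\qquad\kappa=\cos\theta\sin pt .
\end{equation}
On $[t_0,t_1]$, the function $\gamma$ is strictly positive if $\theta\ne0$, and $\kappa'$ is strictly positive if $\theta=0$.

We have $L\notin\pi\N$, because $4K=3j^2$ forces $j$ to be even. Hence $1+\partial_x^2$ with Neumann conditions has a compact self-adjoint inverse $R$ on $L^2(\Omega)$. For a function $g(x,t)$ and two functions $\alpha(t),\beta(t)$, we define
\begin{gather*}
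\cE(g)=\|g\|^2-\int gRg,\\
Q(g,\alpha,\beta)=\int_{t_0}^{t_1}\Big(\gamma(\alpha^2+\beta^2)+\kappa'\cE(g)\Big)dt+\Big(\int\Theta g_x^2-\kappa\,\cE(g)\Big)\Big|_{t_0}^{t_1}.
\end{gather*}
Since $(\partial_x+\partial_x^3)Rg=g_x$, integration by parts gives, for every smooth $g$,
\begin{equation}\label{R}
\frac d{dt}\int gRg=-[g^2]-2[g_{xx}Rg]+2\int(\cL g)Rg .
\end{equation}
Suppose in particular that $\cL g=0$ and $g_{xx}=0$ at both endpoints. Then \eqref{green} and \eqref{R} give $\frac d{dt}\cE(g)=[g_x^2]$. Combining this with \eqref{H} and with \eqref{triple} for $\xi=\Theta$, $w_1=w_2=g_x$, we obtain
\begin{equation}\label{QJ}
Q\big(g,g_x(0,\cdot),g_x(L,\cdot)\big)=-3\int_{t_0}^{t_1}\!\int\Theta_xg_{xx}^2\,dt .
\end{equation}

The next lemma is the nonlinear version of \eqref{QJ}. The function $F$, the two densities in Step 1, and the multiplier in Step 3 of its proof come from \cite[Sections 4 and 5]{ZL}. We give all the details that we need.

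\begin{lem}\label{nl}
Let $u$ be a smooth solution of \eqref{kdv} on $[t_0,t_1]$, whose norm $\epsilon$ in $X_T$ is sufficiently small. There is a smooth function $\varphi$ such that
\begin{gather}
u=-6(\varphi_{xx}+\varphi_x^2),\qquad\cL\varphi=2\varphi_x^3,\label{miura}\\
\|\varphi\|_{L^\infty H^2}+\|\varphi\|_{L^2H^3}\lesssim\epsilon,\qquad\|\varphi(t_1)\|_{H^2}\lesssim\|u(t_1)\|.\label{bounds}
\end{gather}
Let $\alpha$ and $\beta$ be the values of $e^\varphi\varphi_x$ at $x=0$ and $x=L$, and put
\begin{align*}
X&=\|\varphi\|_{L^\infty L^2}+\|\varphi\|_{L^2H^1}+\|\alpha\|_{L^2}+\|\beta\|_{L^2},\\
Y&=\|\varphi\|_{L^2L^2}+\|\varphi(t_0)\|_{H^2}+\|\varphi(t_1)\|_{H^2}.
\end{align*}
Then
\begin{gather}
X\lesssim Y+\|\alpha\|_{L^2}+\|\beta\|_{L^2},\qquad X^3\lesssim\epsilon Y^2,\label{XY}\\
-\frac16\int\Theta u\,\Big|_{t_0}^{t_1}=Q(\varphi,\alpha,\beta)+O(\epsilon Y^2).\label{moment}
\end{gather}
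\end{lem}

\begin{proof}
\textbf{Step 1 - The Lax pair:} Let $a=u/6$. We solve
\[
F_{xx}=-aF,\qquad F_t=a_xF-(1+2a)F_x,\qquad(F,F_x)(0,t_1)=(1,0).
\]
To do so, we impose the second equation and its $x$ derivative at $x=0$, which is a linear system of ODEs in time for $(F,F_x)(0,\cdot)$. We then extend $F$ by the first equation. The second equation holds everywhere because
\[
(\partial_x^2+a)\big(F_t-a_xF+(1+2a)F_x\big)=-(\cL a+6aa_x)F=0 .
\]
For small $\epsilon$, the first equation gives $\|F-1\|_{H^2}\lesssim\|F-1\|+\epsilon$ at each time, as well as $\|F(t_1)-1\|_{H^2}\lesssim\|u(t_1)\|$. The second equation then gives
\[
\|F_t\|\lesssim(1+\|a_x\|)\|F-1\|+\epsilon+\|a_x\|.
\]
By Gronwall's lemma, $\|F-1\|_{L^\infty H^2}\lesssim\epsilon$. Also $F_{xxx}=-(aF)_x$ is $O(\epsilon)$ in $L^2L^2$. Hence $\varphi=\log F$ satisfies \eqref{bounds}. Since $\cL F=3F_xF_{xx}/F$, it satisfies \eqref{miura}.

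It follows from \eqref{miura} that $\cL e^{\pm2\varphi}=(6\varphi_x^2e^{\pm2\varphi})_x$, and that $\varphi_{xx}=-\varphi_x^2$ at the endpoints. Thus the densities $s=\frac12\sinh2\varphi$ and $b=\sinh^2\varphi$ satisfy
\[
\cL s=(6\varphi_x^2s)_x,\qquad\cL b=\big(3\varphi_x^2(1+2b)\big)_x,
\]
and at the endpoints $6\varphi_x^2s-s_{xx}=3\varphi_x^2(1+2b)-b_{xx}=F_x^2$. By \eqref{green}, for any smooth $\chi$,
\begin{align}
\frac d{dt}\int Hs&=[HF_x^2]-6\int H_x\varphi_x^2s,\label{ids}\\
\frac d{dt}\int\chi b&=\int\big(b\cL\chi-3\chi_x\varphi_x^2(1+2b)\big)+\big[\chi(F_x^2-b)+\chi_xb_x-\chi_{xx}b\big].\label{idb}
\end{align}

\textbf{Step 2 - Proof of \eqref{XY}:} We have $X+Y\lesssim\epsilon$ and $\|\varphi\|_{L^\infty(\Omega)}^2\lesssim\|\varphi\|\,\|\varphi\|_{H^1}$. Hence
\begin{equation}\label{inter}
\|\varphi\|_{L^4L^\infty}\lesssim X,\qquad\|\varphi\|_{L^2L^\infty}\lesssim(XY)^{1/2}.
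\end{equation}
Integrate \eqref{idb} in time with $\chi=x$ and with $\chi=L-x$. This shows that each of $L\|\beta\|_{L^2}^2$ and $L\|\alpha\|_{L^2}^2$ equals
\[
3\int_{t_0}^{t_1}\!\int\varphi_x^2(1+2b)\,dt+O\big(Y^2+XY+X^{3/2}Y^{1/2}\big).
\]
The choice $\chi=1$ gives $\|\varphi\|^2_{L^\infty L^2}\lesssim Y^2+XY+\|\alpha\|_{L^2}^2+\|\beta\|_{L^2}^2$. By Young's inequality, we obtain the first estimate in \eqref{XY}, and also $X\lesssim Y+\|\varphi_x\|_{L^2L^2}$. Interpolation with \eqref{bounds} gives $\|\varphi_x\|_{L^2L^2}\lesssim Y^{2/3}\epsilon^{1/3}$, and the second estimate follows.

\smallskip
\textbf{Step 3 - The cubic term:} Let $S(x,t)=\int_0^xs(y,t)\,dy$. Then $|S|\lesssim X$ and $\cL S=6\varphi_x^2s+s(0,t)-\alpha^2$. Take $\chi=2H_xS$ in \eqref{idb}. By \eqref{prod}, $\cL\chi=2H_x\cL S+6(H_{xx}s)_x$. The integrand on the right of \eqref{idb} therefore equals
\[
-6H_x\varphi_x^2s+2H_xb\,\big(s(0,t)-\alpha^2\big)+6b\,(H_{xx}s)_x-6H_{xx}S\varphi_x^2(1+2b).
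\]
By \eqref{inter}, the last three terms are $O(X^3)$ in $L^1L^1$. At the endpoints we have $\chi=0$, $|\chi_x|\lesssim X$ and $|\chi_{xx}|\lesssim X+|\varphi|$. So the time integral of the boundary term is also $O(X^3)$. Finally, $\int\chi b=O(X^3)$ at every time. We conclude that
\begin{equation}\label{cubic}
\int_{t_0}^{t_1}\!\int H_x\varphi_x^2s\,dt=O(X^3).
\end{equation}

\textbf{Step 4 - Proof of \eqref{moment}:} By \eqref{miura}, $-\frac16\int\Theta u=\int H\varphi+\int\Theta\varphi_x^2$. At the times $t_0$ and $t_1$ we have $s-\varphi=O(Y^3)$. Hence \eqref{ids}, \eqref{cubic}, \eqref{XY} and \eqref{H} give
\[
-\frac16\int\Theta u\,\Big|_{t_0}^{t_1}=\int_{t_0}^{t_1}\big(\gamma(\alpha^2+\beta^2)-\kappa(\beta^2-\alpha^2)\big)dt+\int\Theta\varphi_x^2\,\Big|_{t_0}^{t_1}+O(\epsilon Y^2).
\]
From \eqref{idb} with $\chi=1$ and from \eqref{R}, we get
\[
\beta^2-\alpha^2=\frac d{dt}\Big(\cE(\varphi)+\int(b-\varphi^2)\Big)+[b-\varphi^2]+2[\varphi_x^2R\varphi]+4\int\varphi_x^3R\varphi .
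\]
Here $b-\varphi^2=O(\varphi^4)$, $|R\varphi|\lesssim X$ and $|\varphi_x|\lesssim\epsilon$. We multiply by $\kappa$ and integrate by parts in time. All terms except those containing $\cE(\varphi)$ are $O(X^3+Y^3)$, and \eqref{moment} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obs}]
Choose $\psi\in C_c^\infty(\Omega)$ with $\int\Theta(\cdot,t_0)\psi=-6$. Suppose that the theorem fails for this $\psi$. Then there are solutions $u_j$ with $u_j(t_0)=\rho_j\psi$ such that
\[
0<\rho_j\to0,\qquad\|V_j\|_{L^2}\to0,\qquad\|u_j(t_1)\|=o(\rho_j).
\]
By (F1) and density, we may assume that the $u_j$ are smooth. We apply Lemma \ref{nl}, with $\epsilon_j\to0$. Put
\[
N_j=Y_j\quad\text{if }\theta=0,\qquad N_j=Y_j+\|\alpha_j\|_{L^2}+\|\beta_j\|_{L^2}\quad\text{if }\theta\ne0,
\]
and let $(g_j,\tilde\alpha_j,\tilde\beta_j)=(\varphi_j,\alpha_j,\beta_j)/N_j$. When $\theta=0$, the form $Q$ does not depend on its last two arguments, and we disregard them. The left hand side of \eqref{moment} equals $-\rho_j(1+o(1))$. Therefore
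\begin{equation}\label{neg}
\rho_j\lesssim N_j^2,\qquad\limsup_{j\to\infty}Q(g_j,\tilde\alpha_j,\tilde\beta_j)\le0 .
\end{equation}

\textbf{Step 1 - The weak limit:} Along a subsequence, $g_j\rightharpoonup g$ in $L^2L^2$. If $\theta\ne0$, we may also assume that $(\tilde\alpha_j,\tilde\beta_j)\rightharpoonup(\alpha,\beta)$ in $L^2$. Since $N_j\to0$, it follows from \eqref{miura}, \eqref{bounds} and \eqref{neg} that $g_j(t_1)\to0$ in $H^2$ and $\partial_x^2g_j(t_0)\to0$ in $L^2$. So we may assume that $g_j(t_0)$ converges in $H^2$ to an affine function $d_0+d_1x$.

By \eqref{XY}, $X_j^2/N_j\to0$. Hence $\cL g_j\to0$ in $L^1L^1$, and the boundary values of $\partial_x^2g_j$ tend to $0$ in $L^1(t_0,t_1)$. In particular, $\partial_tg_j$ is bounded in $L^1H^{-3}$. The Aubin--Lions--Simon lemma \cite{Sim} gives $g_j\to g$ in $L^2H^{-1}$. As $R$ is compact, it follows that $Rg_j\to Rg$ in $L^2L^2$. If $\theta\ne0$, then $g_j$ is bounded in $L^2H^1$ by \eqref{XY}, and so $g_j\to g$ in $L^2L^2$.

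Thus every term of $Q(g_j,\tilde\alpha_j,\tilde\beta_j)$ converges to the corresponding term of $Q(g,\alpha,\beta)$, except possibly
\begin{equation}\label{top}
\int_{t_0}^{t_1}\kappa'\|g_j\|^2dt\quad(\theta=0),\qquad\int_{t_0}^{t_1}\gamma\,(\tilde\alpha_j^2+\tilde\beta_j^2)\,dt\quad(\theta\ne0).
\end{equation}
Here $g(t_0)=d_0+d_1x$ and $g(t_1)=0$. The terms in \eqref{top} are weakly lower semicontinuous. Hence $Q(g,\alpha,\beta)\le0$.

\smallskip
\textbf{Step 2 - The limit vanishes:} Extend $(g,\alpha,\beta)$ by zero for $t>t_1$, and by $(d_0+d_1(x-t+t_0),d_1,d_1)$ for $t<t_0$. Let $\xi$ be smooth and compactly supported in time, with $\xi+\xi_{xx}=0$ at both endpoints. If $\theta=0$, assume also that $\xi_x=0$ there. We apply \eqref{green} to $\xi$ and $g_j$ on $[t_0,t_1]$, pass to the limit, and add the same identity for $t<t_0$. This gives
\begin{equation}\label{weak}
\int_\R\int g\,\cL\xi\,dt=\int_\R\big(\xi_x(0,t)\alpha-\xi_x(L,t)\beta\big)dt .
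\end{equation}

Let $g^\delta$ be the convolution of $g$ in time with an even mollifier supported in $[-\delta,\delta]$. By \eqref{weak}, $\cL g^\delta=0$, so $g^\delta$ is smooth. Comparing \eqref{weak} with \eqref{green}, we see that $g^\delta_{xx}=0$ at both endpoints. If $\theta\ne0$, we also see that the boundary values of $g^\delta_x$ are the mollifications of $\alpha$ and $\beta$. Hence $z^\delta=g^\delta_{xx}$ is a loop supported in $[t_0-\delta,t_1+\delta]$. For small $\delta$ this interval lies in the interior of $I$.

The identity \eqref{QJ}, written on this larger interval, shows that
\[
3J(z^\delta)\to Q(g,\alpha,\beta)\le0\qquad\text{as }\delta\to0 .
\]
Write $\hat z^\delta=\hat f^\delta\Psi$. By Proposition \ref{lin}, $f^\delta\to0$ in $L^2(I)$. Hence $\hat z^\delta(\cdot,\omega)\to0$ for each real $\omega$. This means that the Fourier transform in time of the distribution $g_{xx}$, which is compactly supported in time, vanishes. So $g_{xx}=0$.

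Together with $\cL g=0$, this forces $g$ to be an affine function of $x-t$ on $\Omega\times\R$. Since $g=0$ for $t>t_1$, we get $g=0$ and $d_0=d_1=0$. If $\theta\ne0$, then also $\alpha=\beta=0$.

\smallskip
\textbf{Step 3 - Conclusion:} By Steps 1 and 2, $Q(g_j,\tilde\alpha_j,\tilde\beta_j)$ differs from the term in \eqref{top} by $o(1)$. The normalization now gives $\|g_j\|_{L^2L^2}\to1$ if $\theta=0$, and $\|\tilde\alpha_j\|_{L^2}+\|\tilde\beta_j\|_{L^2}\to1$ if $\theta\ne0$. The weights in \eqref{top} are bounded below by a positive constant. This contradicts \eqref{neg}.
\end{proof}

\section{Controllability}
We now prove Theorem \ref{con} by the power series method of \cite{CC04,Cer,CC09}. In this section $L\in\mathcal N\setminus2\pi\N$ is arbitrary, and $T>\sum_j\pi/p_j$.

\subsection{Second order model}
Let $\Theta_j=e^{ip_jt}G(x,p_j)$. For a loop $z$, define $\mathbf J(z)\in\C^n$ by
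\[
\mathbf J_j(z)=\frac12\int_\R\int\partial_x\Theta_j\,z^2\,dt .
\]
Suppose that $z$ is supported in $(0,T)$. Let $y$ solve $\cL y=-zz_x$, with zero initial data and with the boundary conditions of \eqref{kdv} for $V=0$. By \eqref{green}, $\int\Theta_j(T)y(T)=\mathbf J_j(z)$. Thus $\mathbf J(z)$ is a system of coordinates for the projection of $y(T)$ onto $M$.

\begin{lem}\label{span}
There are loops $z_1,\dots,z_r$ with disjoint supports in $(0,T)$ such that the vectors $\mathbf J(z_i)$ span $\C^n$ over $\R$ and $\sum_i\mathbf J(z_i)=0$.
\end{lem}

\begin{proof}
Let $w(t)=\Re\sum_jc_je^{ip_jt}$ be nonnegative on $(0,T)$. Then
\[
\sum_{\sigma\in\{0,1\}^n}w\Big(t+\sum_j\sigma_j\frac\pi{p_j}\Big)=0,
\]
and all terms are nonnegative for small $t>0$. So $w\equiv0$ and all $c_j$ vanish. (Bounds of this kind for the gaps between zeros are known; see \cite{KO}.) Consequently, $0$ is an interior point of the convex hull of the curve $\mathbf e(t)=(e^{ip_jt})_j$, $0<t<T$. Choose distinct times $s_1,\dots,s_r\in(0,T)$ and numbers $a_i>0$ such that the vectors $\mathbf e(s_i)$ span $\C^n$ over $\R$ and $\sum_ia_i^2\mathbf e(s_i)=0$.

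Next, we show that for every small $\delta>0$ there is a loop $z$ supported in $[0,\delta]$ with $\mathbf J_j(z)\ne0$ for all $j$. Let $\Sigma_j$ be the symbol associated with $p_j$. For fixed $L$, the computation which gave \eqref{asy} shows that
\[
\Sigma_j(\omega)\sim C_j\,\omega^{-\mu_j}\exp(\sqrt3L\omega^{1/3})\qquad\text{as }\omega\to+\infty,
\]
with $C_j>0$. Take $0\ne f_0\in\cG([0,\delta])$ and $f(t)=f_0(t)\cos\varpi t$. By dominated convergence,
\[
\frac1{\Sigma_j(\varpi)}\int_\R\Sigma_j(\omega)\hat f(\omega-\tfrac{p_j}2)\overline{\hat f(\omega+\tfrac{p_j}2)}\,d\omega\ \longrightarrow\ \pi\int_0^\delta e^{ip_jt}f_0^2\,dt\ne0\qquad\text{as }\varpi\to\infty .
\]
By \eqref{cplx}, the loop $\hat z=\hat f\Psi$ has the required property when $\varpi$ is large.

Finally, put $z_i=a_iz(\cdot,\cdot-s_i)$. Then $\mathbf J_j(z_i)=a_i^2e^{ip_js_i}\mathbf J_j(z)$, and the supports are disjoint and contained in $(0,T)$ if $\delta$ is small.
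\end{proof}

\subsection{Nonlinear model}

\begin{proof}[Proof of Theorem \ref{con}]
Let $V_i=\partial_xz_i(L,\cdot)$. By (F2), there is a bounded linear map $\Gamma:M^\perp\to L^2(0,T)$ such that the control $\Gamma\zeta$ steers the linearised model from $0$ to $\zeta$. For $\sigma\in\R$, $\lambda\in\R^r$, $\zeta\in M^\perp$ and $w\in L^2(\Omega)$, solve \eqref{kdv} with
\[
u_0=\sigma^2w,\qquad V=\sigma\sum_i\lambda_iV_i+\sigma^2\Gamma\zeta .
\]
By (F1), $u(T)$ depends smoothly on these parameters when $\sigma$ is small. It vanishes to second order at $\sigma=0$, because the $z_i$ are loops. Hence $\mathcal F(\sigma,\lambda,\zeta,w)=\sigma^{-2}u(T)$ extends smoothly to $\sigma=0$, and
\[
\mathcal F(0,\lambda,\zeta,0)=\zeta+y_\lambda(T).
\]
Here $y_\lambda$ is the function $y$ associated with the loop $\sum_i\lambda_iz_i$. Since the supports are disjoint, the projection of $y_\lambda(T)$ onto $M$ has coordinates $\sum_i\lambda_i^2\mathbf J(z_i)$.

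Take $\lambda^0=(1,\dots,1)$ and $\zeta^0=-y_{\lambda^0}(T)$. By Lemma \ref{span}, we have $\zeta^0\in M^\perp$ and $\mathcal F(0,\lambda^0,\zeta^0,0)=0$, and the derivative of $\mathcal F$ with respect to $(\lambda,\zeta)$ is onto at this point. By the implicit function theorem, there is $c>0$ such that the equation $\mathcal F=w'$ has a solution near $(\lambda^0,\zeta^0)$ whenever $|\sigma|$, $\|w\|$ and $\|w'\|$ are less than $c$. Thus any two states of norm less than $c\sigma^2$ are joined by a control of norm $O(\sigma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Local controllability implies local null controllability. By Theorem \ref{obs}, the latter fails for every $T<\max_j\pi/p_j$. By Theorem \ref{con}, the former holds for every $T>\sum_j\pi/p_j$. For $n=1$ the two bounds coincide, and \eqref{p} gives the formula.
\end{proof}

\end{document}
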